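\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
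\newcommand{\cP}{\mathcal{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divi}{div}
\numberwithin{equation}{section}

\title[Manin's Conjecture on One-Sided Compactifications]{Equidistribution of Adelic Height Balls and Manin's Conjecture on One-Sided Compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Manin's conjecture, equivariant compactifications, geometric invariant theory, equidistribution, growth in finite groups}
\subjclass[2020]{14G05; 11G50; 22E40; 14L24}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected, absolutely almost simple group over a number field. Let $X$ be a smooth projective compactification of $G$ with strict normal crossings boundary, equivariant for left translations but not necessarily for right translations. We prove that the number of rational points of $G$ of anticanonical height at most $T$ has the order of magnitude $T(\log T)^{r-1}$ predicted by Manin's conjecture, where $r$ is the Picard rank. When $G$ is anisotropic we prove the conjecture itself, with Peyre's constant and equidistribution.\par
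The main tools are a linear stability property of the boundary, Kempf's optimal filtrations, and the Bourgain--Gamburd method.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Counting rational points on a variety with a large symmetry group often comes down to an equidistribution problem on a homogeneous space. Let $X$ be a smooth projective variety over a number field $k$, let $r$ be the rank of $\Pic X$, and let $H$ be an anticanonical height. The following prediction was made for Fano varieties in \cite{FMT89,BM90}, and the constant was supplied in \cite{Pey95}. It has since been studied for equivariant compactifications of linear algebraic groups, whether or not they are Fano.

\begin{conjecture}[Manin, Peyre]
After the removal of a thin set, the number of points of $X(k)$ with $H\leq T$ is asymptotic to $c\,T(\log T)^{r-1}$, where $c$ is Peyre's constant.
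\end{conjecture}

Franke, Manin and Tschinkel \cite{FMT89} proved the asymptotic formula for flag varieties. Batyrev and Tschinkel \cite{BT98} proved it for toric varieties, and Chambert-Loir and Tschinkel \cite{CLT02} for compactifications of vector groups. Wonderful compactifications of semisimple groups were treated by Shalika, Takloo-Bighash and Tschinkel \cite{STBT07}, and by Gorodnik, Maucourant and Oh \cite{GMO08}, who used adelic mixing. Later work \cite{GO11,GTBT15,Yan18} covers certain spaces with large semisimple stabilizers.

The results on semisimple groups require that both left and right translations extend to $X$. Much less is known if only left translations do. The closest earlier work is that of Takloo-Bighash and Tanimoto \cite{TBT16}, who studied a one-sided compactification of $\mathrm{PGL}_2$ by means of automorphic forms. They point out that the birational geometry is more complicated in the one-sided case, and that this affects the count. We know of no result in the literature that gives the order of magnitude for general one-sided compactifications, even of $\mathrm{SL}_2$.

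The difficulty can be seen at one prime $q$. A two-sided height selects complete Hecke orbits, to which mixing applies. A one-sided height selects only the $\F_q$-points of a subvariety of a Hecke orbit, and this subvariety may be a curve or a point. This is an arithmetic counterpart of the problem of expanding translates of curves, which Yang \cite{Yan20} solved with the help of geometric invariant theory. In this article we carry his method over to rational points.

\subsection{The order of magnitude}\label{subsect:order}
Throughout, $G$ is a simply connected, absolutely almost simple group over $k$. We fix a smooth projective variety $X\supset G$ to which left translations extend. We assume that $D=X\setminus G$ is geometrically a strict normal crossings divisor. For example, $X$ may be an equivariant log resolution of the projective closure of any free orbit in any representation of $G$.

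Let $D_1,\dots,D_r$ be the $k$-irreducible components of $D$. They form a basis of $\Pic X$, because $G$ has trivial Picard group and no non-constant units. Let $H$ be the height attached to any smooth adelic metric on $-K_X$. Write $\A$ for the adeles of $k$.

\begin{theorem}[Order of magnitude]\label{thm:order}
For every non-empty open set $\mathcal{W}\subset X(\A)$ and all large $T$, we have
\begin{equation}
\#\{\gamma\in G(k)\cap\mathcal{W}\colon H(\gamma)\leq T\}\asymp T(\log T)^{r-1}.
\end{equation}
\end{theorem}

A thin set is not dense in $X(\A)$ \cite[Theorem 3.5.3]{Ser92}, so removing one does not change the order of magnitude. The upper bound is a standard comparison with a volume. The content of the theorem is the lower bound.

\subsection{The asymptotic formula}
Let $\tau$ be Peyre's Tamagawa measure on $X(\A)$. Let $\omega$ be a non-zero invariant volume form on $G$, and write $\divi\omega=-\sum_\alpha\kappa_\alpha D_\alpha$. Put
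\[
c_0=\frac{1}{(r-1)!\,\kappa_1\cdots\kappa_r}.
\]

\begin{theorem}[Manin--Peyre conjecture]\label{thm:manin}
Suppose that $G$ is anisotropic over $k$. Then for every continuous function $\phi$ on $X(\A)$,
\begin{equation}
\lim_{T\to\infty}\frac{1}{T(\log T)^{r-1}}\sum_{\gamma\in G(k),\ H(\gamma)\leq T}\phi(\gamma)=c_0\int_{X(\A)}\phi\,\mathrm{d}\tau .
\end{equation}
For $\phi=1$ the right-hand side is Peyre's constant.
\end{theorem}

This applies, for instance, to norm-one groups of central division algebras, and to the spin and special unitary groups of definite forms, whenever they are absolutely almost simple.

The height extends to a function on $G(\A)$. Let $B_T=\{g\in G(\A)\colon H(g)\leq T\}$. We use the Tamagawa measure on $G(\A)$, for which $[G]=G(\A)/G(k)$ has volume one \cite{Kot88}. Theorem \ref{thm:manin} comes from the following result.

\begin{theorem}[Equidistribution of height balls]\label{thm:balls}
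Suppose that $G$ is anisotropic. Then for all continuous functions $f$ on $[G]$ and $\phi$ on $X(\A)$,
\[
\int_{B_T}\phi(g)\Bigl(f(gG(k))-\int_{[G]}f\Bigr)\mathrm{d}g=o(\vol B_T).
\]
\end{theorem}

\begin{remark}
For isotropic $G$ we do not prove an asymptotic formula. Our argument excludes escape of mass on a subset of $B_T$ of positive proportion, but not on the parts of $B_T$ that involve very large primes. We also do not treat other heights, or groups that are not simply connected.
\end{remark}

\subsection{Linear stability and the strategy of proof}
A point of $B_T$ meets the boundary at finitely many primes. Revealing these primes a few at a time produces a random walk on $[G]$, with each step at a new prime.

Yang's key idea \cite{Yan20} is to derive the behavior of translates from \emph{linear stability}, the impossibility of contracting a vector along a whole family. He proves it by varying Kempf's optimal destabilizing subgroup \cite{Kem78} in the direction of the flow, after a Bruhat decomposition has put both in one torus. We use this scheme as follows.
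\begin{enumerate}[(1)]
\item A single boundary divisor may contract a rational vector, like a curve in one of Yang's unstable Schubert varieties. But all the divisors together, with suitable weights, expand every non-invariant vector (Proposition \ref{prop:stability}).
\item Yang's variation argument, applied to the optimal filtration of a lattice, turns this into non-divergence (Lemma \ref{lem:variation}).
\item Linear stability also keeps the walk away from subgroups (Proposition \ref{prop:nonfocus}).
\end{enumerate}

Ratner's theorem is not available here, since there is no expansion at any fixed place. Instead we show that the rational point attached to the walk is spread out modulo a power of most primes $\fp$ in a certain range. A final step at $\fp$ then equidistributes by the spectral gap. The increments of the walk depend on its position, so they are not independent. We overcome this by a union bound over blocks of rapidly decreasing length (Proposition \ref{prop:spread}).

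Several other ideas are borrowed. Recurrence of random walks through expansion in representations goes back to Eskin and Margulis \cite{EM04}. Non-concentration followed by flattening and a spectral gap is the scheme of Bourgain and Gamburd \cite{BG08}; see \cite{BH24} for a version on homogeneous spaces. The passage from $\Q$ to most primes is in the spirit of Gallagher's larger sieve \cite{Gal71}. The use of the prime factors of a typical modulus follows Hooley \cite{Hoo64} and Kowalski and Soundararajan \cite{KS21}. The final unfolding is that of \cite{DRS93}.

\subsection{Organization of the paper}
In Section \ref{sect:stability}, we prove linear stability and define the walk.\par
In Section \ref{sect:nondiv}, we use optimal filtrations to prove non-divergence.\par
In Section \ref{sect:focusing}, we show that the increments avoid cosets of subgroups.\par
In Section \ref{sect:gap}, we record a spectral gap modulo prime powers.\par
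In Section \ref{sect:equi}, we prove that the walk equidistributes.\par
In Section \ref{sect:count}, we decompose the height balls and prove the main theorems.

\section{Linear stability along the boundary}\label{sect:stability}
\subsection{Heights and local models}
Let $d=\dim G$, and let $\fg$ be the Lie algebra of $G$.

\begin{lemma}\label{lem:kappa}
We have $\kappa_\alpha\geq1$ for all $\alpha$, and $\kappa_\alpha\geq2$ for some $\alpha$.
\end{lemma}
\begin{proof}
The action defines a map $\fg\otimes\cO_X\to T_X(-\log D)$, whose determinant vanishes to order $\kappa_\alpha-1$ along $D_\alpha$. If every $\kappa_\alpha$ were $1$, this map would be an isomorphism. The right-invariant $1$-forms would then be global logarithmic forms, hence closed \cite[Corollaire 3.2.14]{Del71}. This would make $\fg$ abelian.
\end{proof}

We number the divisors so that $\kappa_1\geq2$. Fix a number field $F\supset k$, Galois over $\Q$, over which $G$ splits and all geometric components of $D$ are defined. Fix a finite set $S$ of places, containing the infinite ones. We take $S$ so large that our fixed data have good integral models outside $S$, and that these models define the metric. Put $K_\fq=G(\cO_\fq)$ for $\fq\notin S$.

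A prime $\fq\notin S$ is called \emph{split} if the rational prime $q$ below it splits completely in $F$. Then $k_\fq=\Q_q$. The letters $\fp$ and $p$ are related in the same way.

We have $H=\prod_vH_v$ with $H_v(g)=\|\omega(g)\|_v$. For $\fq\notin S$, the function $H_\fq\geq1$ is left $K_\fq$-invariant, and it equals $1$ exactly on $K_\fq$. The other $H_v$ are bounded below. The ratio $H_v(og)/H_v(g)$ extends continuously to $G(k_v)\times X(k_v)$. So for each $\varepsilon>0$ there is a neighborhood $\cO$ of $1$ in $G(\A)$ with
\begin{equation}\label{eq:round}
\bigl|\log H(og)-\log H(g)\bigr|\leq\varepsilon\qquad(o\in\cO,\ g\in G(\A)).
\end{equation}

For split $\fq$, let $\Sigma_{\alpha,\fq}\subset G(k_\fq)$ be the set of points that meet $D_\alpha$, and whose total intersection multiplicity with $D$ is one. On this set $H_\fq=q^{\kappa_\alpha}$. It is a finite union of cosets $K_\fq z$, and we write $|\Sigma_{\alpha,\fq}|$ for their number.

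The measure $H_\fq^{-1}|\omega|_\fq$ is the canonical measure on $X(\cO_\fq)$. Hence a Haar-random point of $\Sigma_{\alpha,\fq}$ reduces to a uniform $\F_q$-point of $D_\alpha^\circ$, the part of $D_\alpha$ in the smooth locus of $D$. By the Lang--Weil estimate,
\begin{equation}\label{eq:sigma}
|\Sigma_{\alpha,\fq}|=r_\alpha q^{\kappa_\alpha-1}\bigl(1+O(q^{-1/2})\bigr),\qquad \int_{G(k_\fq)\setminus K_\fq}H_\fq^{-1}|\omega|_\fq\ll q^{-1},
\end{equation}
where $r_\alpha$ is the number of geometric components of $D_\alpha$.

\subsection{Two representations}
Fix a faithful representation $\rho_0$ of $G$. By Nori \cite{Nor87} and Larsen and Pink \cite{LP11}, there is $N_0$ with the following property. For large split $\fp$, every proper subgroup of $G(\F_p)$ lies in a proper algebraic subgroup of degree at most $N_0$. It therefore lies in the zero set of a polynomial of degree at most $N_0$ that does not vanish on $G$.

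Let $\cM$ be the matrix algebra spanned by $G$ in the representation $\bigoplus_{i\leq N_0}\rho_0^{\otimes i}$, and let $e=\dim\cM$. We regard $G$ as a subset of $\cM$, acting by left multiplication. After enlarging $S$, for every split $\fp$,
\begin{equation}\label{eq:span}
\text{no proper subgroup of $G(\F_p)$ spans the reduction of $\cM$ modulo $\fp$.}
\end{equation}
Subalgebras of $\cM$ are understood to be defined over $k$ and to contain $1$. A proper subalgebra is never $G$-stable.

Fix $k$-bases of $\fg$ and $\cM$. Give their exterior powers the standard local norms, Hermitian at infinite places, with the normalization of the product formula. Let $E$ be a $k$-subspace of $\fg$ or $\cM$, with Pl\"ucker vector $w$. For $g\in G(\A)$ put
\[
h_g(E)=\sum_v\log\|g_vw\|_v,\qquad h(E)=h_1(E)\geq0.
\]
Let $\|g_v\|_v\geq1$ be the largest operator norm of $g_v^{\pm1}$ on these exterior powers, and let $\|g\|=\prod_v\|g_v\|_v$. Then $\|gg'\|\leq\|g\|\|g'\|$, and
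\begin{equation}\label{eq:lip}
|h_{gg'}(E)-h_{g'}(E)|\leq\log\|g\|,\qquad h_{g\gamma}(E)=h_g(\gamma E)\quad(\gamma\in G(k)).
\end{equation}
The number of $\gamma\in G(k)$ with $\|\gamma\|\leq B$ is $O(B^{C})$ for some $C$.

Let $\ell\geq1$ be an integer bounding the pole orders, along each $D_\alpha$, of the entries of $g^{\pm1}$ in all these representations. Then
\begin{equation}\label{eq:norm}
\|g\|\ll H(g)^\ell\quad(g\in G(\A)),\qquad \|z\|_\fq\leq q^\ell\quad(z\in\Sigma_{\alpha,\fq}).
\end{equation}
For a non-zero rational vector $w$ in one of the exterior powers, let $\lambda_\alpha(w)\in[-\ell,\ell]$ be the order of the pole of $g\mapsto gw$ along $D_\alpha$. It is negative if the map vanishes along $D_\alpha$. We use the same notation for regular functions on $G$.

Fix a very ample divisor $\mathcal{L}$ on $X$, and put $\beta_\alpha=3\,(D_\alpha\cdot\mathcal{L}^{d-1})\geq3$.

\begin{proposition}[Linear stability]\label{prop:stability}
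If $w$ is not $G$-invariant, then $\sum_\alpha\beta_\alpha\lambda_\alpha(w)\geq3$.
\end{proposition}
\begin{proof}
Some coordinate $f$ of $g\mapsto gw$ is non-constant, so it has a zero on $G$. Thus $\divi f=Z-\sum_\alpha\lambda_\alpha(f)D_\alpha$ with $Z$ effective and non-zero. Intersecting with $\mathcal{L}^{d-1}$ gives $\sum_\alpha\beta_\alpha\lambda_\alpha(f)\geq3$. Finally, $\lambda_\alpha(w)\geq\lambda_\alpha(f)$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $w$ be the Pl\"ucker vector of $E$. For all split $\fq$ with $O(1+h(E))$ exceptions, we have
\[
\|zw\|_\fq=q^{\lambda_\alpha(w)}\|w\|_\fq
\]
for all $z\in\Sigma_{\alpha,\fq}$ outside a subset of relative measure $O(1/q)$.
\end{lemma}
\begin{proof}
For $|\lambda|\leq\ell$, the vectors with $\lambda_\alpha\leq\lambda$ form a subspace $U_\lambda$, together with $0$. For $w\in U_\lambda$, the leading term of $gw$ is a vector-valued section $s_w$ of $\cO(\lambda D_\alpha)$ over $D_\alpha^\circ$, depending linearly on $w$. If $\lambda_\alpha(w)=\lambda$, then $s_w$ is non-zero on every geometric component, since these are Galois conjugate.

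On each component choose finitely many algebraic points at which no non-zero $s_w$ vanishes simultaneously. Evaluation at these points gives a finite list of linear forms over a fixed number field. For each component, some form $l$ in the list has $l(w)\neq0$. Outside a fixed finite set of places we have $|l(w)|\leq\|w\|$, and at the remaining places this holds up to a constant. By the product formula, equality fails at only $O(1+h(E))$ primes.

Take $\fq$ below none of these primes, and scale $w$ to be primitive at $\fq$. Then $s_w$ is non-zero modulo $\fq$ on every component. It lies in a fixed linear system, so it vanishes at $O(q^{d-2})$ of the $\asymp q^{d-1}$ points of $D_\alpha^\circ(\F_q)$. The asserted equality holds whenever $z$ reduces to any other point.
\end{proof}

\subsection{The walk}\label{subsect:walk}
Let $n\geq1$ and $M>1+\max_\alpha\beta_\alpha$ be integers, to be chosen in Section \ref{sect:equi}. Choose pairwise disjoint intervals of positive length
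\[
I_{t,\alpha}\subset[\beta_\alpha,\ \beta_\alpha+1/(r\ell)]\quad(1\leq t\leq n,\ 1\leq\alpha\leq r),\qquad I_*\subset[M,M+1],
\]
so short that
\begin{equation}\label{eq:short}
\kappa_1|I_*|+\sum_{t,\alpha}\kappa_\alpha|I_{t,\alpha}|\leq\tfrac12.
\end{equation}
Let $Q$ be a large parameter. \emph{The constants $C_i$, $c_i$, $\eta_i$ below do not depend on $n$ or $M$.} The meaning of ``large $Q$'' may depend on $n$, $M$ and the intervals, but never on the starting point of the walk.

Let $\cP_{t,\alpha}$ be the set of split primes with $\log q/\log Q\in I_{t,\alpha}$. Define $\cP_*$ from $I_*$ in the same way, and let $\cP$ be the union of all these sets. By the prime ideal theorem, the sum of $1/q$ over each set has a positive limit as $Q\to\infty$. We give each set the probability measure proportional to $1/q$.

In \emph{round} $t$ we choose independently, for each $\alpha$, a random prime $\fq\in\cP_{t,\alpha}$ and a uniformly random coset in $K_\fq\backslash\Sigma_{\alpha,\fq}$. We use fixed coset representatives, and let $z_t\in G(\A)$ be the product of the $r$ representatives chosen. By \eqref{eq:norm}, $\|z_t\|\leq Q^{C_1}$. The rounds are independent, and the walk is
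\[
g_t=z_t\cdots z_1g_0\qquad(0\leq t\leq n).
\]
The underlying probability space is finite.

\begin{definition}\label{def:admissible}
A starting point $g_0\in G(\A)$ is \emph{admissible} if:
\begin{enumerate}[(a)]
\item $\log\|g_0\|\leq Q^{1/2}$;
\item $g_{0,\fq}=1$ for all but at most $Q^{1/2}$ primes $\fq\in\cP$;
\item $g_0\in b\,G(k)$ for some $b$ with $\|b\|\leq Q^{\ell+1}$.
\end{enumerate}
\end{definition}

In Sections \ref{sect:stability}--\ref{sect:equi}, the point $g_0$ is admissible and $Q$ is large.

\begin{proposition}\label{prop:expand}
There is $\eta_1>0$ with the following property. Fix the first $s$ rounds. Let $E$ be a subspace of $\fg$ or $\cM$ which is not $G$-stable and has $h(E)\leq Q$. Then for $s<t\leq n$:
\begin{enumerate}[(a)]
\item $h_{g_t}(E)-h_{g_{t-1}}(E)\geq\log Q$ with probability at least $1-Q^{-1/2}$;
\item $h_{g_t}(E)-h_{g_s}(E)\geq\frac12(t-s)\log Q$ with probability at least $1-Q^{-\eta_1(t-s)}$.
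\end{enumerate}
\end{proposition}
\begin{proof}
Different rounds use different primes. Hence the increment in (a) depends only on round $t$. Each prime of that round has probability at most $Q^{-2}$. We discard the $O(Q)$ primes that are exceptional in Lemma \ref{lem:generic} or in Definition \ref{def:admissible}(b), as well as the exceptional cosets. This costs probability $O(1/Q)$. Otherwise the increment is $\sum_\alpha\lambda_\alpha(w)\log q_\alpha$, where $q_\alpha$ is the norm of the prime chosen for $\alpha$. By Proposition \ref{prop:stability} and the choice of intervals, this is at least $2\log Q$. This proves (a).

The increments are independent, and each is at least $-C_1\log Q$. Put $\theta=1/(2+2C_1)$. If (b) fails, then (a) fails in at least $\theta(t-s)$ rounds. This has probability at most $2^{t-s}Q^{-\theta(t-s)/2}$. So we may take $\eta_1=\theta/3$.
\end{proof}

\section{Non-divergence and Kempf's optimal filtrations}\label{sect:nondiv}
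On subspaces of $\fg$, the function $h_g$ is the negative of the Arakelov degree for a Hermitian lattice of degree zero. It is submodular:
\[
h_g(E\cap E')+h_g(E+E')\leq h_g(E)+h_g(E').
\]
By Stuhler \cite{Stu76} and Grayson \cite{Gra84}, there is a canonical filtration $0=E_0\subset\dots\subset E_m=\fg$, with slopes $\mu_{(1)}<\dots<\mu_{(m)}$, such that
\begin{equation}\label{eq:HN}
h_g(E)-h_g(E_{i-1})\geq\mu_{(i)}\dim(E/E_{i-1})\qquad(E_{i-1}\subset E\subset E_i),
\end{equation}
with equality for $E=E_i$. It plays the role of Kempf's optimal filtration. We have $h_g(E_i)\leq0$. Applying submodularity to $E\cap E_i$ and $E_{i-1}$ and summing over $i$, we get for every $E$
\begin{equation}\label{eq:HNlower}
h_g(E)\geq\sum_i\mu_{(i)}\dim\frac{E\cap E_i}{E\cap E_{i-1}}.
\end{equation}

Define the instability of $g$ by $\Phi(g)=\sum_i\mu_{(i)}^2\dim(E_i/E_{i-1})$. It is right $G(k)$-invariant. The slopes, counted with multiplicity, have sum zero, and $\mu_{(1)}\geq-\log\|g\|$. Hence $\Phi(g)^{1/2}\leq d^2\log\|g\|$.

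The next lemma is the lattice version of the variation argument in \cite[\S2]{Yan20}.

\begin{lemma}\label{lem:variation}
Let $g,g'\in G(\A)$ and $a,s\geq0$. Suppose that $|h_{g'}(E)-h_g(E)|\leq s$ for all $E\subset\fg$. Suppose also that $h_{g'}(E_i)-h_g(E_i)\geq a$ for the proper non-zero members $E_i$ of the canonical filtration of $g$. Then
\[
\Phi(g')\leq\Phi(g)-2a\,d^{-1/2}\,\Phi(g)^{1/2}+4ds^2.
\]
\end{lemma}
\begin{proof}
By the Bruhat decomposition, there is a basis $u_1,\dots,u_d$ of $\fg$ adapted to the canonical filtrations of both $g$ and $g'$. Let $\mu,\mu'\in\R^d$ list the slopes of the $u_i$ in the two filtrations. Thus $\Phi(g)=\|\mu\|^2$ and $\Phi(g')=\|\mu'\|^2$. For $\xi\in\R^d$ put
\[
E_x(\xi)=\operatorname{span}\{u_i\colon\xi_i\leq x\},\qquad W_g(\xi)=-\int_\R h_g(E_x(\xi))\,\mathrm{d}x.
\]
By \eqref{eq:HNlower}, $h_g(E_x(\xi))\geq\sum_{\xi_i\leq x}\mu_i$, with equality if $\xi=\mu$. Since $\sum_i\mu_i=0$, integration gives
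\[
W_g(\xi)\leq(\mu,\xi),\qquad W_g(\mu)=\|\mu\|^2.
\]
Likewise $W_{g'}(\mu')=\|\mu'\|^2$.

Put $\Delta=W_{g'}-W_g$ and $y=\|\mu'-\mu\|$. The spaces $E_x(\mu)$ and $E_x(\mu')$ differ only for $x$ in a set of measure at most $\sqrt d\,y$. So $|\Delta(\mu')-\Delta(\mu)|\leq2s\sqrt d\,y$, and
\[
\|\mu'\|^2=W_g(\mu')+\Delta(\mu')\leq(\mu,\mu')+\Delta(\mu)+2s\sqrt d\,y.
\]
It follows that
\[
\|\mu'\|^2-\|\mu\|^2=2\bigl(\|\mu'\|^2-(\mu,\mu')\bigr)-y^2\leq2\Delta(\mu)+4s\sqrt d\,y-y^2\leq2\Delta(\mu)+4ds^2.
\]
Finally, $\Delta(\mu)\leq-a(\mu_{(m)}-\mu_{(1)})\leq-a\,d^{-1/2}\|\mu\|$.
\end{proof}

\begin{lemma}\label{lem:reduction}
If $S$ is large enough, then every $g\in G(\A)$ can be written as $b\gamma$ with $\gamma\in G(k)$, with $b_\fq\in K_\fq$ for $\fq\notin S$, and with $\log\|b\|\ll1+\Phi(g)^{1/2}$.
\end{lemma}
\begin{proof}
Let $\mathsf{T}$ be a maximal $k$-split torus. Let $\mathsf{T}^+\cong\R_{>0}^{\dim\mathsf{T}}$ be embedded diagonally in its points at the infinite places. By reduction theory \cite{Bor63,PR94}, $G(\A)=\Omega_0\mathsf{T}^+G(k)$ with $\Omega_0$ compact. Write $g=oa\gamma$ accordingly.

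For each root $\chi$ of $\mathsf{T}$, fix a rational line $E_\chi$ in its root space. By \eqref{eq:HNlower},
\[
\log|\chi(a)|_\A=h_g(\gamma^{-1}E_\chi)+O(1)\geq-\Phi(g)^{1/2}-O(1).
\]
The roots are symmetric and span the character space. Hence $\log\|a\|\ll1+\Phi(g)^{1/2}$. Take $b=oa$.
\end{proof}

\begin{proposition}[Non-divergence]\label{prop:nondiv}
There is $C_2$ with the following property. Put
\[
\Omega=\{b\in G(\A)\colon\|b\|\leq Q^{C_2},\ b_\fq\in K_\fq\text{ for }\fq\notin S\}.
\]
With probability at least $1-Q^{-1/3}$, we have $g_t\in\Omega\,G(k)$ for all $0\leq t\leq n$.
\end{proposition}
\begin{proof}
A proper non-zero member $E_i$ of the canonical filtration of $g_{t-1}$ is not $G$-stable, because $\fg$ is simple. It satisfies $h(E_i)\leq\log\|g_{t-1}\|\leq Q$. By Proposition \ref{prop:expand}(a), with probability at least $1-ndQ^{-1/2}$, Lemma \ref{lem:variation} applies in every round with $a=\log Q$ and $s=C_1\log Q$.

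In that case $\Phi$ grows by at most $4dC_1^2(\log Q)^2$ in any round. It does not grow at all when $\Phi^{1/2}\geq2d^{3/2}C_1^2\log Q$. Also $\Phi(g_0)^{1/2}\leq d^2(\ell+1)\log Q$ by admissibility. So $\Phi(g_t)^{1/2}\ll\log Q$ for all $t$, with a constant independent of $n$. Now apply Lemma \ref{lem:reduction}.
\end{proof}

For each $g\in\Omega\,G(k)$, fix a decomposition $g=b\gamma$ with $b\in\Omega$ and $\gamma\in G(k)$. We say that the walk is \emph{alive} at time $t$ if $g_s\in\Omega\,G(k)$ for all $s\leq t$. We then write $g_s=b_s\gamma_s$, and define the increments
\begin{equation}\label{eq:increment}
\delta_{s,t}=\gamma_t\gamma_s^{-1}=b_t^{-1}z_t\cdots z_{s+1}b_s\in G(k)\qquad(s<t).
\end{equation}
They are integral at every prime of $\cP_*$, and $\|\delta_{s,t}\|\leq Q^{C_3(t-s)}$ with $C_3=C_1+2C_2$.

\section{Behavior of the increments near subgroups}\label{sect:focusing}
\begin{proposition}\label{prop:nonfocus}
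There are $\eta_2>0$ and $C_4$ with the following property. Let $t-s\geq C_4$, and fix the first $s$ rounds. For every proper subalgebra $\cB\subset\cM$ and every $\delta_0\in G(k)$,
\[
\Prob\bigl(\text{alive at time $t$, and }\delta_{s,t}\in\cB\delta_0\bigr)\leq Q^{-\eta_2(t-s)}.
\]
\end{proposition}
\begin{proof}
Let $L$ be a large integer, to be chosen, and put $C_4=L^e$. For $0\leq i\leq e$ put $m_i=\lfloor(t-s)/L^i\rfloor\geq1$. Let $\cB_i$ be the subalgebra generated by the elements $\delta\in\cB\cap G(k)$ with $\|\delta\|\leq Q^{2C_3m_i}$. These algebras decrease with $i$ and have dimension between $1$ and $e-1$. So $\cB_i=\cB_{i+1}$ for some $i<e$. Call this algebra $\cB'$. It is spanned by products of at most $e$ generators of $\cB_{i+1}$, so
\[
h(\cB')\leq2e^2C_3m_{i+1}\log Q+O(1).
\]

Put $u=t-m_i$, and fix the first $u$ rounds. We may assume that some continuation realizes the event in the statement. Let $\delta_1$ be its value of $\delta_{u,t}$. Let $\delta$ be the value for any other such continuation. A subalgebra contains the inverses of its invertible elements, so $\delta\delta_1^{-1}\in\cB$. Since $\|\delta\delta_1^{-1}\|\leq Q^{2C_3m_i}$, we get $\delta\delta_1^{-1}\in\cB'$.

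Consider the subspace $E=\gamma_u^{-1}\delta_1^{-1}\cB'$. It is determined by the first $u$ rounds and the choice of $\delta_1$. It is not $G$-stable, and $h(E)\leq Q$. On the event in question, $\gamma_tE=\delta\delta_1^{-1}\cB'=\cB'$. Hence by \eqref{eq:lip},
\[
h_{g_t}(E)-h_{g_u}(E)=h_{b_t}(\cB')-h_{b_u}(\gamma_uE)\leq h(\cB')+2C_2\log Q\leq C_5m_{i+1}\log Q,
\]
where $C_5$ does not depend on $L$. Choose $L>2C_5$. Then the right-hand side is less than $\frac12m_i\log Q$. By Proposition \ref{prop:expand}(b), this has probability at most $Q^{-\eta_1m_i}$. Since $m_i\geq(t-s)/(2L^e)$, we may take $\eta_2=\eta_1/(2L^e)$.
\end{proof}

For $1\leq m\leq n$, let $\mathcal{D}_m$ be the set of $\delta\in G(k)$ that are integral at all primes of $\cP_*$ and satisfy $\|\delta\|\leq Q^{C_3m}$. We have $|\mathcal{D}_m|^2\leq Q^{C_6m}$. Put $\sigma=1/(4e+4)$.

\begin{lemma}\label{lem:sieve}
Let $\nu$ be a probability measure on $\mathcal{D}_n$. Suppose that $\nu(\cB\delta_0)\leq Q^{-M}$ for all proper subalgebras $\cB$ and all $\delta_0\in G(k)$. Then for all $\fp\in\cP_*$ outside a set of probability $Q^{-1}$, the image of $\nu$ in $G(\F_p)$ gives mass at most $p^{-\sigma}$ to every coset of every proper subgroup.
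\end{lemma}
\begin{proof}
Sample $\delta_0,\dots,\delta_e$ independently from $\nu$. If the algebra generated by $\delta_1\delta_0^{-1},\dots,\delta_i\delta_0^{-1}$ is proper, the next sample enlarges it with probability at least $1-Q^{-M}$. So with probability at least $1-eQ^{-M}$, the elements $\delta_i\delta_0^{-1}$ generate $\cM$.

In that case some $e$ words of length at most $e$ in these elements form a basis of $\cM$. Their determinant is non-zero and has height $Q^{O_n(1)}$. It is therefore divisible by $O_n(1)$ primes of $\cP_*$. If all the $\delta_i$ lie in one coset of a proper subgroup modulo $\fp$, then $\fp$ divides this determinant by \eqref{eq:span}.

Let $\nu_{\max}(\fp)$ be the largest mass of such a coset. Each prime of $\cP_*$ has probability $O(Q^{-M})$, so $\E_\fp\,\nu_{\max}(\fp)^{e+1}\ll Q^{-M}$. Here the constants may depend on $n$, $M$ and the intervals. By Markov's inequality, outside a set of probability $O(Q^{-M/2})\leq Q^{-1}$ we have $\nu_{\max}(\fp)\leq Q^{-M/(2e+2)}$. This is at most $p^{-\sigma}$, since $p\leq Q^{2M}$.
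\end{proof}

\section{A spectral gap modulo prime powers}\label{sect:gap}
Put $j=2\ell$. For split $\fp$ let $\bG_\fp=G(\cO_\fp/\fp^j)$. This is the group of $\Z/p^j$-points of a simply connected Chevalley group. The argument of this section is that of \cite{BG08}; for related lifting arguments see \cite{BV12}. We include it because we need a power saving that is uniform in the measure.

\begin{lemma}\label{lem:lift}
There is $C$ such that for large $p$, every symmetric set $B\subset\bG_\fp$ that contains $1$ and surjects onto $G(\F_p)$ satisfies $B^C=\bG_\fp$.
\end{lemma}
\begin{proof}
For large $p$, the Lie algebra $\fg(\F_p)$ is simple and is an irreducible $G(\F_p)$-module. It is isomorphic to each layer of the congruence filtration. Let $u(\cdot)$ be a root subgroup. A lift of $u(1)$ modulo $p^2$ has the form $u(1)(1+pY)$. Its $p$-th power is
\[
u(p)\Bigl(1+p\sum_{i=0}^{p-1}\Ad u(-i)\,Y\Bigr)=u(p)\neq1,
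\]
because a polynomial of degree less than $p-1$ sums to zero over $\F_p$. Thus $G(\Z/p^2)\to G(\F_p)$ does not split. A set-theoretic section with values in $B$ is therefore not a homomorphism modulo $p^2$. So $B^3$ contains an element congruent to $1+pY$ modulo $p^2$, with $Y\neq0$.

Conjugating by $B$ and multiplying, we obtain all bounded sums of elements $\pm\Ad(g)Y$ within a bounded power of $B$. Choose $u$ not fixing $Y$. Then $x\mapsto\Ad u(x)Y$ is a non-constant polynomial of bounded degree. Its top-order finite differences, with steps $x,1,\dots,1$, fill a line as $x$ varies. Some $d$ conjugates of this line span $\fg(\F_p)$. So a bounded power of $B$ fills the first layer. Commutators then fill the later layers one at a time, since $[\fg,\fg]=\fg$.
\end{proof}

For a probability measure $\nu$ on $\bG_\fp$, put $T_\nu\varphi(y)=\sum_\delta\nu(\delta)\varphi(\delta y)$. All $\ell^2$-norms in this section refer to counting measure.

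\begin{proposition}\label{prop:gap}
There is $c_1>0$ such that the following holds for large $p$. Suppose that the image of $\nu$ in $G(\F_p)$ gives mass at most $p^{-\sigma}$ to every coset of every proper subgroup. Then $T_\nu$ has norm at most $p^{-c_1}$ on functions of mean zero.
\end{proposition}
\begin{proof}
We use two results.
\begin{enumerate}[(i)]
\item \cite[Lemma 1.4.1]{Tao15} Let $\pi$ be a symmetric probability measure on a finite group, and let $R\geq2$. If $\|\pi*\pi\|_2>R^{-1}\|\pi\|_2$, then there are an $R^{O(1)}$-approximate group $A$ and an element $x$ with $|A|\leq R^{O(1)}\|\pi\|_2^{-2}$ and $\pi(xA)\geq R^{-O(1)}$.
\item \cite{BGT11,PS16} A generating set $A$ of a finite simple group $\mathsf{S}$ of Lie type satisfies $A^3=\mathsf{S}$ or $|A^3|\geq|A|^{1+\varepsilon}$, where $\varepsilon>0$ depends only on the rank.
\end{enumerate}
Let $\pi_0$ be the symmetric measure with $T_{\pi_0}=T_\nu^*T_\nu$, and let $\pi$ be a convolution power of $\pi_0$. It satisfies the same bound on cosets as $\nu$. Put $R=p^{\varepsilon'}$ with $\varepsilon'$ small, and suppose that $\|\pi*\pi\|_2>R^{-1}\|\pi\|_2$. Take $A$ as in (i), and let $\bar A$ be its image in the simple quotient $\mathsf{S}$ of $G(\F_p)$.

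By the bound on cosets, $\bar A$ generates $\mathsf{S}$ and $|\bar A|\geq p^\sigma R^{-O(1)}$. Since $|\bar A^3|\leq R^{O(1)}|\bar A|$, (ii) gives $\bar A^3=\mathsf{S}$ when $\varepsilon'$ is small. Let $Z$ be the group of $\Z/p^j$-points of the center of $G$, which has bounded order. Lemma \ref{lem:lift}, applied to $A^3Z$, gives $|\bG_\fp|\leq R^{O(1)}|A|$. For small $\varepsilon'$ we conclude that $\|\pi\|_2^2\leq p^{1/2}/|\bG_\fp|$.

Thus each squaring reduces the norm by a factor $R$ until this last bound holds. So it holds for $\pi=\pi_0^{*m}$ with some bounded $m$.

The root subgroups generate $\bG_\fp$. So in a non-trivial representation, some $u(1)$ has an eigenvalue $\zeta\neq1$. As $u(1)$ is conjugate to $u(x^2)$ for every unit $x$, each $\zeta^{x^2}$ is also an eigenvalue. Hence the dimension is at least $(p-1)/2$. If $\lambda$ is the norm of $T_\nu$ on functions of mean zero, then
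\[
\tfrac12(p-1)\lambda^{4m}\leq\operatorname{Tr}T_\pi^2=|\bG_\fp|\,\|\pi\|_2^2\leq p^{1/2}.\qedhere
\]
\end{proof}

\section{Equidistribution of the walk}\label{sect:equi}
\subsection{The last step}
By a \emph{test function} we mean a compactly supported continuous function $f$ on $[G]$ which is left invariant under a compact open subgroup of $G(\A_{\mathrm{fin}})$. Put $f_0=f-\int_{[G]}f$. For large split $\fp$, define
\[
F_\fp(x)=\frac{1}{|\Sigma_{1,\fp}|}\sum_{z\in K_\fp\backslash\Sigma_{1,\fp}}f_0(zx).
\]
By \eqref{eq:norm}, $F_\fp$ is left invariant under the kernel $K(\fp^j)$ of $K_\fp\to\bG_\fp$.

We use the uniform decay of matrix coefficients \cite{COU01,Oh02}; see \cite[\S3]{GMO08} for number fields. It gives $c_2\in(0,1]$ such that
\[
\bigl|\langle f_0(g\,\cdot),f_0\rangle\bigr|\ll p^{-c_2}\|f_0\|_2^2\qquad(g\in G(k_\fp)\setminus K_\fp)
\]
whenever $\fp$ is split and $f_0\in L^2([G])$ is $K_\fp$-invariant of mean zero. Since $\kappa_1\geq2$, we have $|\Sigma_{1,\fp}|\gg p$. Expanding the square, we obtain
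\begin{equation}\label{eq:L2}
\|F_\fp\|_{L^2([G])}^2\ll_fp^{-c_2}.
\end{equation}

\begin{lemma}\label{lem:last}
If $M$ is large enough, independently of $n$, then the following holds for every test function $f$, every $\theta>0$, all large $Q$ and all $\fp\in\cP_*$. The set
\[
A_\fp=\{b_\fp^{-1}\bmod\fp^j\colon b\in\Omega,\ |F_\fp(bG(k))|>\theta\}
\]
has at most $p^{-c_2/2}|\bG_\fp|$ elements.
\end{lemma}
\begin{proof}
By uniform continuity, there is a compact product neighborhood $\cO$ of $1$ in $G(\A)$ with $|f(ox)-f(x)|\leq\theta/2$ for all $o\in\cO$ and all $x$. Its component at every large prime $\fp$ is $K_\fp$. Let $\cO'$ be obtained by replacing this component with $K(\fp^j)$. Then $|F_\fp(ox)-F_\fp(x)|\leq\theta/2$ for $o\in\cO'$.

For each element of $A_\fp$ choose a corresponding $b$. The sets $\cO'b$ are disjoint, each has volume $\gg1/|\bG_\fp|$, and $|F_\fp|>\theta/2$ on them. They lie in $\{\|g\|\leq Q^{C_2+1}\}$, which maps at most $Q^{C_7}$-to-one to $[G]$. By \eqref{eq:L2},
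\[
|A_\fp|/|\bG_\fp|\ll_{f,\theta}Q^{C_7}p^{-c_2}.
\]
It suffices to take $M>2C_7/c_2$.
\end{proof}

We fix such an $M$ from now on.

\subsection{Spreading modulo most primes}
If the walk is alive at time $t$, its \emph{frame} at $\fp\in\cP_*$ is
\[
y_{t,\fp}=b_{t,\fp}^{-1}\bmod\fp^j\in\bG_\fp.
\]
The rounds do not involve $\fp$. So \eqref{eq:increment} gives $y_{t,\fp}=\delta_{s,t}\,y_{s,\fp}$.

\begin{proposition}\label{prop:spread}
For a suitable $n$, the following holds for all large $Q$. Let $A_\fp\subset\bG_\fp$, $\fp\in\cP_*$, be any sets with $|A_\fp|\leq p^{-c_2/2}|\bG_\fp|$. Choose $\fp\in\cP_*$ at random, independently of the walk. Then
\[
\Prob\bigl(\text{alive at time $n$, and }y_{n,\fp}\in A_\fp\bigr)\leq(\log Q)^{-5}.
\]
\end{proposition}
\begin{proof}
Put $c=\min(c_1,c_2/4)$, and fix an integer $J$ with $Jc\geq jd+1$. Choose integers $n_J\geq\max(C_4,4M/\eta_2)$ and, successively,
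\[
n_{i-1}\geq(2C_6/\eta_2+2)\,n_i\qquad(i=J,\dots,1).
\]
Put $t_{-1}=0$, $t_i=n_0+\dots+n_i$ and $n=t_J$. Call a family $(A_\fp)$ \emph{$i$-small} if
\[
|A_\fp|\leq\min\bigl(p^{ic},\ p^{-c_2/2}|\bG_\fp|\bigr)\quad\text{for all }\fp\in\cP_*.
\]
The family in the statement is $J$-small. So it suffices to prove the following claim and apply it with $i=J$ and $a=6$.

\begin{claim}
Let $0\leq i\leq J$ and $a>0$, and put $\theta=(\log Q)^{-a}$. For large $Q$ and every $i$-small family, the event
\[
\mathcal{E}=\bigl\{\text{alive at time $t_i$, and }\Prob_\fp(y_{t_i,\fp}\in A_\fp)>\theta\bigr\}
\]
has probability at most $Q^{-\eta_2n_i/2}$.
\end{claim}

We argue by induction on $i$. For $\delta,\delta'\in\mathcal{D}_{n_i}$, put
\[
A_\fp(\delta,\delta')=\delta^{-1}A_\fp\cap\delta'^{-1}A_\fp.
\]
Let $A'_\fp(\delta,\delta')$ be this set if it has at most $p^{(i-1)c}$ elements, and the empty set otherwise. Write $y_\fp=y_{t_{i-1},\fp}$. Call a history up to time $t_{i-1}$ \emph{exceptional} if it is alive and
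\[
\Prob_\fp\bigl(y_\fp\in A'_\fp(\delta,\delta')\bigr)>\theta^2/2\quad\text{for some }\delta,\delta'\in\mathcal{D}_{n_i}.
\]
If $i=0$, every $A'_\fp$ is empty, so no history is exceptional. If $i\geq1$, each family $(A'_\fp(\delta,\delta'))$ is $(i-1)$-small. We apply the claim for $i-1$, with $2a+1$ in place of $a$, and take a union bound over all pairs. The exceptional histories then have probability at most
\[
Q^{C_6n_i-\eta_2n_{i-1}/2}\leq\tfrac12Q^{-\eta_2n_i/2}.
\]

Now fix a history that is alive and not exceptional. It remains to show that $\mathcal{E}$ has conditional probability less than $\frac12Q^{-\eta_2n_i/2}$. Suppose not. Let $\nu$ be the law of $\delta_{t_{i-1},t_i}$, conditioned on this history and on $\mathcal{E}$. It is supported on $\mathcal{D}_{n_i}$. By Proposition \ref{prop:nonfocus},
\[
\nu(\cB\delta_0)\leq2Q^{-\eta_2n_i/2}\leq Q^{-M}
\]
for all proper $\cB$ and all $\delta_0$. By Lemma \ref{lem:sieve}, Proposition \ref{prop:gap} applies to $\nu$ for all $\fp$ outside a set of probability $Q^{-1}$. For these $\fp$, and independent $\delta,\delta'$ of law $\nu$,
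\[
\E\,|A_\fp(\delta,\delta')|=\|T_\nu1_{A_\fp}\|_2^2\leq\frac{|A_\fp|^2}{|\bG_\fp|}+p^{-2c_1}|A_\fp|\leq2p^{(i-2)c}.
\]
By Markov's inequality, $A_\fp(\delta,\delta')\neq A'_\fp(\delta,\delta')$ with probability at most $Q^{-1}+2Q^{-Mc}$, taken over $\fp$, $\delta$ and $\delta'$. Since the history is not exceptional, we obtain
\begin{equation}\label{eq:pairs}
\Prob_{\fp,\delta,\delta'}\bigl(y_\fp\in A_\fp(\delta,\delta')\bigr)\leq\theta^2/2+Q^{-1}+2Q^{-Mc}<\theta^2.
\end{equation}

On the other hand, $\Prob_\fp(\delta y_\fp\in A_\fp)>\theta$ for every $\delta$ in the support of $\nu$, by the definition of $\mathcal{E}$. By the Cauchy--Schwarz inequality, the left-hand side of \eqref{eq:pairs} equals
\[
\E_\fp\Bigl[\nu\{\delta\colon\delta y_\fp\in A_\fp\}^2\Bigr]>\theta^2.
\]
This contradiction proves the claim.
\end{proof}

We now fix this $n$, and then the intervals of Section \ref{subsect:walk}. Combining Proposition \ref{prop:nondiv}, Lemma \ref{lem:last} and Proposition \ref{prop:spread}, we obtain the main result of this section.

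\begin{theorem}\label{thm:walk}
Let $f$ be a test function and $\theta>0$. For all large $Q$ and every admissible $g_0$,
\[
\Prob\bigl(|F_\fp(g_nG(k))|>\theta\bigr)\leq(\log Q)^{-4},
\]
where the probability is over the walk and the prime $\fp\in\cP_*$.
\end{theorem}

\section{Counting rational points}\label{sect:count}
\subsection{Decomposing the height ball}
Put $V(T)=\vol B_T$. By Chambert-Loir and Tschinkel \cite[\S4.4]{CLT10}, for every continuous $\phi$ on $X(\A)$,
\begin{equation}\label{eq:volume}
\int_{B_T}\phi\,\mathrm{d}g=\Bigl(c_0\int\phi\,\mathrm{d}\tau+o(1)\Bigr)T(\log T)^{r-1}.
\end{equation}
In particular, for large $T$,
\begin{equation}\label{eq:volume2}
V(T/x)\ll V(T)/x\quad(x\geq1),\qquad\int_{B_T}H(g)^{-1}\mathrm{d}g\ll(\log T)^r.
\end{equation}

A \emph{configuration} $\bq$ at scale $Q$ consists of one prime from each $\cP_{t,\alpha}$, said to be of type $\alpha$, and one prime from $\cP_*$, said to be of type $1$. Let $\Sigma_\bq$ be the product of the corresponding sets $\Sigma_{\alpha,\fq}$. Let $|\Sigma_\bq|$ be its number of cosets, and let $H_\bq=\prod q^{\kappa_\alpha}$ be the value of the height on it. By \eqref{eq:sigma},
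\begin{equation}\label{eq:weight}
|\Sigma_\bq|\asymp H_\bq\,\Prob(\bq),
\end{equation}
where $\Prob(\bq)$ is the probability that the walk and its last step use these primes.

We say that $g\in G(\A)$ \emph{contains} $\bq$ if its components at these primes lie in $\Sigma_\bq$. Let $R_Q(g)$ be the number of configurations at scale $Q$ contained in $g$. Let $g^\circ$ be obtained from $g$ by putting $1$ in place of each component $g_\fq\in K_\fq$ with $\fq\in\cP$.

\begin{lemma}\label{lem:decompose}
Let $f$ be a test function and $\theta>0$. Let $\phi\geq0$ be a continuous function on $X(\A)$ that depends on finitely many places. Let $T\to\infty$ with $\log Q\geq(\log T)^{1/2}$. Suppose that $g^\circ$ is admissible whenever $H(g)\leq T/H_\bq$ for some $\bq$. Then
\[
\Bigl|\int_{B_T}\phi f_0R_Q\,\mathrm{d}g\Bigr|\leq\theta\int_{B_T}\phi R_Q\,\mathrm{d}g+o(V(T)).
\]
\end{lemma}
\begin{proof}
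Let $B(\bq)$ be the set of $g\in B_{T/H_\bq}$ with $g_\fq\in K_\fq$ at all primes of $\bq$. For large $Q$, the function $\phi$ does not depend on the places in $\cP$, and $f_0$ is left $K_\fq$-invariant for $\fq\in\cP$. By Fubini's theorem,
\begin{align}
\int_{B_T}\phi R_Q\,\mathrm{d}g&=\sum_\bq|\Sigma_\bq|\int_{B(\bq)}\phi(g)\,\mathrm{d}g,\label{eq:fubini}\\
\int_{B_T}\phi f_0R_Q\,\mathrm{d}g&=\sum_\bq|\Sigma_\bq|\int_{B(\bq)}\phi(g)\,\E\bigl[F_\fp(g_nG(k))\bigm|\bq\bigr]\mathrm{d}g.\notag
\end{align}
Here the walk starts at $g_0=g^\circ$, and is conditioned to use the primes of $\bq$.

The outcomes with $|F_\fp|\leq\theta$ contribute at most $\theta\int_{B_T}\phi R_Q$. For the other outcomes, note that $|\Sigma_\bq|\ll\Prob(\bq)\,T/H(g)$ for $g\in B(\bq)$, by \eqref{eq:weight}. Since $F_\fp$ is bounded, Theorem \ref{thm:walk} and \eqref{eq:volume2} show that they contribute
\[
\ll(\log Q)^{-4}\int_{B_T}\frac{T}{H(g)}\,\mathrm{d}g\ll T(\log T)^{r-2}.\qedhere
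\]
\end{proof}

We pass to rational points by unfolding. Let $\cO$ be a small relatively compact neighborhood of $1$ satisfying \eqref{eq:round}. Let $\psi\geq0$ be a continuous function supported in $\cO$, of integral one, and left invariant under a compact open subgroup of $G(\A_{\mathrm{fin}})$. Then $f(gG(k))=\sum_{\gamma\in G(k)}\psi(g\gamma)$ is a test function of integral one, and
\begin{equation}\label{eq:unfold}
\int_{B_T}\phi f\,\mathrm{d}g=\sum_{\gamma\in G(k)}\int_\cO\psi(o)\,\phi(o\gamma)\,1_{B_T}(o\gamma)\,\mathrm{d}o .
\end{equation}

\subsection{Proof of the order of magnitude}
\begin{proof}[Proof of Theorem \ref{thm:order}]
Take $\varepsilon=\log2$ in \eqref{eq:round}. By \eqref{eq:unfold} with $\phi=1$, the number of $\gamma$ with $H(\gamma)\leq T$ is at most $\|f\|_\infty V(2T)$. This is the upper bound.

For the lower bound, choose a non-zero continuous $\phi\geq0$ that depends on finitely many places and has support in $\mathcal{W}$. Shrink $\cO$ so that $\cO^{-1}\operatorname{supp}\phi\subset\mathcal{W}$. By \eqref{eq:unfold},
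\[
\#\{\gamma\in G(k)\cap\mathcal{W}\colon H(\gamma)\leq2T\}\gg\int_{B_T}\phi f\,\mathrm{d}g.
\]

By \eqref{eq:short}, there is a fixed $x_0$ such that $Q^{x_0-1/2}\leq H_\bq\leq Q^{x_0}$ for every configuration. Define $Q$ by $T=Q^{x_0+1/2}$. Then
\[
Q^{1/2}\leq T/H_\bq\leq Q.
\]
If $H(g)\leq Q$, then $g_\fq\in K_\fq$ for all $\fq\in\cP$, since these primes have norm at least $Q^3$. Moreover $\|g^\circ\|\leq Q^{\ell+1}$ by \eqref{eq:norm}. It follows that $g^\circ$ is admissible, that $B(\bq)=B_{T/H_\bq}$, and that $R_Q\leq1$ on $B_T$.

By \eqref{eq:fubini}, \eqref{eq:weight} and \eqref{eq:volume}, and since $\tau$ has full support,
\[
\int_{B_T}\phi R_Q\,\mathrm{d}g\gg\sum_\bq H_\bq\,\Prob(\bq)\,\frac{T}{H_\bq}(\log Q)^{r-1}\gg T(\log T)^{r-1}.
\]
Lemma \ref{lem:decompose}, with $\theta=1/2$ and $f=1+f_0$, now gives
\[
\int_{B_T}\phi f\,\mathrm{d}g\geq\int_{B_T}\phi fR_Q\,\mathrm{d}g\geq\frac12\int_{B_T}\phi R_Q\,\mathrm{d}g-o(V(T))\gg T(\log T)^{r-1}.\qedhere
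\]
\end{proof}

\subsection{Proof of the asymptotic formula}
Assume from now on that $G$ is anisotropic, so that $[G]$ is compact.

\begin{proof}[Proof of Theorem \ref{thm:balls}]
By density and linearity, we may assume that $f$ is a test function, and that $\phi\geq0$ depends on finitely many places. Write $\E_T$ for the average over $B_T$. Fix an integer $s$, and put
\[
Q_i=\exp\bigl((M+1)^i(\log T)^{1/2}\bigr)\qquad(1\leq i\leq s).
\]
The sets $\cP$ belonging to these scales are pairwise disjoint.

We first check the hypothesis of Lemma \ref{lem:decompose} at each scale. Let $H(g)\leq T$. Then $\log\|g^\circ\|\ll\log T$, and $g_\fq\notin K_\fq$ for only $O(\log T)$ primes. This gives conditions (a) and (b) of Definition \ref{def:admissible}. Condition (c) holds because $[G]$ is compact.

Next we compute moments. By \eqref{eq:sigma} and \eqref{eq:volume2}, the proportion of $B_{T'}$ on which $g_\fq\notin K_\fq$ is $O(1/q)$, for large $T'$. Prescribe a bounded number of distinct primes from our ranges, with their types. The logarithm of their total height is $o(\log T)$. So by Fubini's theorem, \eqref{eq:volume} and \eqref{eq:sigma}, the proportion of $B_T$ lying in the corresponding sets $\Sigma_{\alpha,\fq}$ is
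\[
(1+o(1))\prod|\Sigma_{\alpha,\fq}|\,q^{-\kappa_\alpha}=(1+o(1))\prod r_\alpha/q,
\]
uniformly in the primes. Summing over the primes, we find a constant $\Lambda>0$ such that
\[
\E_TR_{Q_i}\to\Lambda,\qquad\E_TR_{Q_i}R_{Q_{i'}}\to\Lambda^2\quad(i\neq i'),\qquad\limsup_{T\to\infty}\E_TR_{Q_i}^2\ll1.
\]
For the last bound, note that a pair of configurations at one scale prescribes one or two primes from each range. The constants do not depend on $s$. Hence $\bar R=(s\Lambda)^{-1}\sum_iR_{Q_i}$ satisfies
\[
\limsup_{T\to\infty}\E_T(\bar R-1)^2\ll1/s.
\]

By Lemma \ref{lem:decompose}, $\limsup_T|\E_T\,\phi f_0\bar R|\leq\theta\|\phi\|_\infty$ for every $\theta>0$. Therefore
\[
\limsup_{T\to\infty}|\E_T\,\phi f_0|\ll s^{-1/2}\|\phi f_0\|_\infty.
\]
Let $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manin}]
We may assume that $\phi>0$. Given $\varepsilon>0$, choose $\cO$ satisfying \eqref{eq:round} and such that $|\log\phi(ox)-\log\phi(x)|\leq\varepsilon$ for all $o\in\cO$ and $x\in X(\A)$. Let $N_\phi(T)$ be the sum in the statement. By \eqref{eq:unfold},
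\[
\exp(-\varepsilon)\,N_\phi(T\exp(-\varepsilon))\leq\int_{B_T}\phi f\,\mathrm{d}g\leq\exp(\varepsilon)\,N_\phi(T\exp\varepsilon).
\]
By Theorem \ref{thm:balls}, the middle term is asymptotic to $\int_{B_T}\phi$. Apply \eqref{eq:volume} and let $\varepsilon\to0$.

It remains to identify the constant. The group $\Pic X_{\bar k}$ is the permutation module on the geometric components of $D$, so $H^1(k,\Pic X_{\bar k})=0$ and the Brauer group imposes no condition. Peyre's constant is therefore
\[
\frac{\tau(X(\A))}{(r-1)!}\int_{\operatorname{Eff}(X)^\vee}\exp\langle K_X,y\rangle\,\mathrm{d}y .
\]
This equals $c_0\,\tau(X(\A))$ provided that $D_1,\dots,D_r$ generate the effective cone.

An effective divisor with no boundary component is cut out on $G$ by some $\varphi\in k[G]$, and it is linearly equivalent to $\sum_\alpha\lambda_\alpha(\varphi)D_\alpha$. Suppose that $\lambda_\alpha(\varphi)<0$ for some $\alpha$. Then all left translates of $\varphi$ vanish along $D_\alpha$. Let $w\neq0$ be evaluation at the identity, viewed in the dual of their span. The coordinates of $g\mapsto gw$ are linear combinations of these translates, so the orbit closure of $w$ contains $0$. By Kempf's theorem \cite[Theorem 4.2 and Corollary 4.3]{Kem78}, the unstable $k$-vector $w$ is destabilized by a non-trivial one-parameter subgroup defined over $k$. This is impossible, since $G$ is anisotropic. Hence every $\lambda_\alpha(\varphi)$ is non-negative, and the proof is complete.
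\end{proof}

\end{document}
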